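# Sparse Additive Confounding: Minimax Rates and the Sharp Sparsity Threshold for Root-$n$ Causal Inference

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sparse additive models adjust for many confounders without assuming linearity. We determine how large such a model can be before root-$n$ inference on a treatment effect becomes impossible. Suppose that each nuisance function has at most $s$ components of Hölder smoothness $\alpha$, located among $p\ge n$ dependent covariates of unknown distribution. Root-$n$ estimation is possible if and only if
$$s=O\big(n^{(4\alpha-1)/(8\alpha+2)}(\log p)^{-2\alpha/(4\alpha+1)}\big).$$
We prove this for the average treatment effect when $\alpha>1/2$, and for the expected conditional covariance and the partially linear coefficient when $\alpha>1/4$. For Lipschitz components, the admissible sparsity rises from $n^{1/6}$ under double machine learning to $n^{3/10}$, up to logarithms. On a range of $s$ extending polynomially beyond the threshold, the minimax rate is $n^{-1/2}+s(\sqrt{\log p}/n)^{4\alpha/(4\alpha+1)}$, with no logarithmic gap. The second term is the squared radius for *detecting* a sparse additive signal.

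**Keywords:** causal inference, additive models, high dimensions, double robustness, minimax rates.

## 1. Introduction

Observational studies often record more covariates than subjects. Sparse linear adjustment copes with the dimension but misses nonlinear confounding. Sparse additive models let each of a few unknown covariates act through an arbitrary smooth function. Their estimation theory is well developed (Koltchinskii and Yuan, 2010; Raskutti, Wainwright and Yu, 2012), which makes them natural nuisance models for double machine learning (DML; Chernozhukov et al., 2018).

The limits of root-$n$ inference are understood when only one of the two structures is present. Smoothness alone permits higher-order corrections that improve on DML (Robins et al., 2008, 2009). Under sparsity alone, the condition $s\lesssim\sqrt n/\log p$ cannot be removed in general (Cai and Guo, 2017). To our knowledge, neither the minimax rate nor the root-$n$ threshold has been determined for sparse additive models, which combine the two.

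### 1.1. Causal inference under sparse additive confounding

We observe $n$ independent copies of $(X,T,Y)$, with $X\in[0,1]^p$, a binary treatment $T$, and $Y=Y(T)$ for potential outcomes $Y(0),Y(1)$. The propensity score (PS) is $\pi(x)=P(T=1\mid X=x)$. Our targets are
$$\mu=E\{Y(1)-Y(0)\},\qquad \chi=E\{\mathrm{Cov}(T,Y\mid X)\},\qquad \tau=\chi/E\{\mathrm{Var}(T\mid X)\}.$$
Here $\mu$ is the average treatment effect (ATE), and $\tau$ is the coefficient of $T$ whenever a partially linear model holds.

**Assumption 1 (Basic assumptions).** There are constants $c_0\in(0,1/2)$ and $\kappa_0\ge1$ such that:

(a) $|Y|\le1$, $T\perp\{Y(0),Y(1)\}\mid X$, and $c_0\le\pi\le1-c_0$.

(b) Each $X_j$ has a density with values in $[\kappa_0^{-1},\kappa_0]$, and for all square-integrable $f_j$,
$$\kappa_0^{-1}\sum_j\mathrm{Var}f_j(X_j)\le\mathrm{Var}\sum_jf_j(X_j)\le\kappa_0\sum_j\mathrm{Var}f_j(X_j).$$

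(c) $p\ge n$ and $\ell:=\log p=n^{o(1)}$.

The variance inequality is the additive analogue of bounded eigenvalues. It holds for Gaussian copulas with well-conditioned correlation matrices (Guo and Zhang, 2022).

Fix $R\ge1$. Let $\mathcal A(s,\alpha)$ consist of the functions $c+\sum_{j\in S_0}f_j(x_j)$ with $|c|\le R$, $|S_0|\le s$, and each $f_j$ in the $\alpha$-Hölder ball of radius $R$. Fix a Lipschitz link $\Lambda$ that is $C^3$ near zero, with $\Lambda(0)=1/2$ and $\Lambda'(0)>0$. The logistic link is an example. Under Assumption 1, we study two models:

- $\mathcal M_{\rm cov}(s,\alpha)$: both $E(Y\mid X)$ and $\pi$ belong to $\mathcal A(s,\alpha)$.
- $\mathcal M_{\rm ate}(s,\alpha;s',\alpha')$: both $E(Y\mid X,T=0)$ and $E(Y\mid X,T=1)$ belong to $\mathcal A(s,\alpha)$, and $\pi=\Lambda\circ h$ with $h\in\mathcal A(s',\alpha')$.

The central quantities are
$$t^2:=s\Big(\frac{\sqrt\ell}{n}\Big)^{4\alpha/(4\alpha+1)},\qquad s_*:=n^{(4\alpha-1)/(8\alpha+2)}\,\ell^{-2\alpha/(4\alpha+1)},$$
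so that $\sqrt n\,t^2=s/s_*$.

**Challenges and objectives.** The DML remainder has the order of the squared regression error, $sn^{-2\alpha/(2\alpha+1)}$. We aim to replace it by $t^2$ and to show that nothing smaller is possible. There are two difficulties.

- *Weak confounders.* Components that are too weak to be estimated must still be found. With dependent covariates, the fitting noise of strong components can mask them.
- *A nonlinear weight.* The ATE involves $1/\pi$, which is not additive, so undersmoothing two additive fits does not suffice.

### 1.2. Our contributions

**Selection at the detection rate.** We give a polynomial-time procedure that selects $s$ covariates with approximation error $O_p(t)$, without any minimum signal strength. For $\chi$, it turns the product of two estimation rates into a product of two detection rates.

**Balancing below the noise level.** We construct weights whose systematic imbalance, on every block of basis functions, is smaller than the error of estimating that imbalance directly once the PS pilot is moderately accurate. They give remainder $t^2$ for the ATE, even when the PS is much more complex than the outcome regression (OR).

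**Matching lower bounds.** The term $t^2$ is unavoidable for all three targets, even with binary outcomes and a known uniform design.

*Table 1. Exponents $a$ such that root-$n$ ATE estimation holds up to $s\approx n^a$, for $\alpha>1/2$ and ignoring logarithms.*

| Method | PS model | General $\alpha$ | $\alpha=1$ | $\alpha=2$ |
|---|---|---|---|---|
| DML; Gu (2026) | same $(s,\alpha)$ | $\frac{2\alpha-1}{4\alpha+2}$ | $1/6$ | $3/10$ |
| This paper | none | $\frac{2\alpha-1}{4\alpha+1}$ | $1/5$ | $1/3$ |
| This paper (sharp) | same $(s,\alpha)$ | $\frac{4\alpha-1}{8\alpha+2}$ | $3/10$ | $7/18$ |

**Organization.** Section 2 gives the selection procedure and a baseline estimator. Section 3 constructs the balanced estimator. Section 4 states the main results, and Sections 5 and 6 discuss them. All proofs are in the Supplement.

**Notation.** We write $\|\cdot\|$ for Euclidean and operator norms and $\|\cdot\|_P$ for the $L_2(P)$ norm. Constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on fixed model constants. All $O_p$ and $o_p$ statements are uniform over the model. The sample is split into eight equal folds, numbered $0,\dots,7$, and $P_a$ is the average over fold $a$.

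## 2. Preliminaries: selection and a baseline estimator

### 2.1. A common form and the features

Let $(W,U)$ be one of $(T,1)$, $(1-T,1)$ and $(1,T)$. Define
$$m(x)=E(Y\mid X=x,W=1),\qquad \omega(x)=\frac{E(U\mid X=x)}{E(W\mid X=x)},\qquad\theta=E\{Um(X)\}.$$
The first two choices give $E\{Y(1)\}$ and $E\{Y(0)\}$. The third gives $\chi=E(TY)-\theta$, and replacing $Y$ by $T$ gives the denominator of $\tau$. The nonparametric efficient influence function of $\theta$ is
$$\psi=Um(X)+W\omega(X)\{Y-m(X)\}-\theta.$$

Fix an integer $r\ge2$ exceeding all smoothness indices. Let $V_l$ be the space of piecewise polynomials of degree less than $r$ on $2^l$ equal intervals of $[0,1]$. Choose an orthonormal basis of $V_0$ that starts with the constant function.

To obtain a basis of $V_{l+1}\ominus V_l$, place rescaled copies of an orthonormal basis of $V_1\ominus V_0$ on the $2^l$ intervals, with signs given by the rows of a Hadamard matrix. The resulting orthonormal system is uniformly bounded.

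Let $k$ be the smallest number of the form $r2^l$ that is at least $(n^2/\ell)^{1/(4\alpha+1)}$. Put $D=sk$ and $N=\lfloor n/\ell^4\rfloor$. Then
$$t^2\asymp sk^{-2\alpha}\asymp s\sqrt{k\ell}/n,\qquad \ell=o(k).\tag{1}$$
In particular, $D=o(N)$ implies $t\to0$.

For each covariate, keep the nonconstant basis functions of the largest $V_l$ of dimension at most $N$, and center them by their averages over fold 0. Together with an intercept, they form the feature vector $\phi(x)$.

The first $k-1$ features of a covariate form its *low block*. Each later level forms a *high block*, so the high blocks have sizes $k,2k,4k,\dots$.

### 2.2. Selection by cross products

For $S\subset\{1,\dots,p\}$, regress $Y$ by least squares on the intercept and the low blocks of $S$, using the units of fold $a$ with $W=1$. Let $b^{(a)}(S)$ be the coefficient vector, padded with zeros. Define
$$g^{(a)}(S)=b^{(a)}(S)+P_a\big[W\phi\{Y-\phi^\top b^{(a)}(S)\}\big],\qquad Q_j(S)=\big\langle g^{(1)}_j(S),g^{(2)}_j(S)\big\rangle,$$
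where the subscript $j$ denotes the low block of covariate $j$.

A *forward step* adds the $s$ indices outside $S$ with the largest $Q_j(S)$. A *pruning step* keeps the $s$ indices inside $S$ with the largest $Q_j(S)$. With $\kappa=2\kappa_0^2/c_0$, a *cycle* consists of $J_*=\lceil72\kappa^2\log(8\kappa)\rceil$ forward steps followed by one pruning step.

Starting from the empty set, run $\lceil\log_2n\rceil$ cycles to obtain $\hat S$. Set $\hat b=b^{(3)}(\hat S)$ and $\hat m=\phi^\top\hat b$.

The add-and-prune pattern comes from Dai and Milenkovic (2009) and Needell and Tropp (2009). Multiplying independent estimates is a classical device for quadratic functionals (Bickel and Ritov, 1988). Here it removes a noise contribution of order $k/n$ and leaves fluctuations of order $\sqrt k/n$.

### 2.3. A double cross-fitted estimator

When $(W,U)=(1,T)$, we have $\omega=\pi$. Apply the same procedure to the response $T$ on folds 4, 5 and 6 to obtain $\hat\omega$. Following Newey and Robins (2018), compute $P_7\{U\hat m+\hat\omega(Y-\hat m)\}$. Its average over the eight cyclic shifts of the folds is $\hat\theta_{\rm dc}$.

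**Theorem 2.1 (Double cross-fitting).** *Let Assumption 1 hold, with $(W,U)=(1,T)$, $m\in\mathcal A(s,\alpha)$ and $\pi\in\mathcal A(s',\alpha')$. Define $t',D'$ from $(s',\alpha')$. If $D+D'=o(N)$, then*
$$\hat\theta_{\rm dc}-\theta=n^{-1}\sum_{i=1}^n\psi_i+O_p(tt')+o_p(n^{-1/2}).$$

## 3. The balanced estimator

We now allow any of the three choices of $(W,U)$ and impose no structure on $\omega$. Let $\hat\omega$ be a pilot computed from fold 4. Its *systematic imbalance* is
$$z=E\big[\phi(X)\{U-W\hat\omega(X)\}\big],$$
with the expectation taken over a new observation. Put
$$\hat\Sigma=P_7(W\phi\phi^\top),\quad M=I-\hat\Sigma/\kappa,\quad q=\Big(1-\frac1{2\kappa^2}\Big)^{1/4},\quad i_*=\Big\lceil\frac{\log n}{8\log(1/q)}\Big\rceil.$$

For $0\le i<i_*$, let $\hat z^{(i,1)}$ and $\hat z^{(i,2)}$ be empirical versions of $z$. Each uses its own subsample of fold 5, of size $n_i=\lfloor(1-q^2)q^{2i}n/16\rfloor$. Starting from $L_0=I$, repeat the following steps for $i=0,\dots,i_*-1$.

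1. For every block $B$, compute $Q_{i,B}=\langle(L_i\hat z^{(i,1)})_B,(L_i\hat z^{(i,2)})_B\rangle$.
2. Select blocks in decreasing order of $Q_{i,B}/|B|$ until their total size reaches $N$. Let $\Pi_i$ be the coordinate projection on these blocks and the intercept. Its rank is at most $2N$.
3. Set $L_{i+1}=M\Pi_iL_i$.

Finally, define
$$G=\kappa^{-1}\sum_{i<i_*}\Pi_iL_i,\qquad \tilde\omega=\hat\omega+\phi^\top G\,P_6\{\phi(U-W\hat\omega)\}.$$
The estimator $\hat\theta_{\rm bal}$ is the average of $P_7\{U\hat m+W\tilde\omega(Y-\hat m)\}$ over the eight cyclic shifts. Apart from the pilot, it is computed in polynomial time.

The weights use $(X,W)$ from the evaluation fold, while the OR is fitted on other folds. This asymmetric arrangement is due to Bradic, Wager and Zhu (2019) and Zhang, Chakrabortty and Bradic (2023). Balancing against moments from an auxiliary sample appears in Wang and Shah (2024), and truncated Richardson iterations appear in Cohen, Dahmen and DeVore (2002). In our construction, the correction is linear once the blocks are chosen, and its noise contracts geometrically together with its signal.

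## 4. Theoretical results

### 4.1. Upper bounds, lower bounds and the threshold

**Assumption 2 (Pilot).** We have $\|\hat\omega\|_\infty\le C$ and $\|\hat\omega-\omega\|_P=O_p(\delta)$ for some $\delta=O(1)$.

**Theorem 4.1 (Balanced estimator).** *Let Assumptions 1 and 2 hold, with $m\in\mathcal A(s,\alpha)$, $\alpha>1/2$ and $D=o(N)$. Then*
$$\hat\theta_{\rm bal}-\theta=n^{-1}\sum_{i=1}^n\psi_i+O_p\Big(t^2+t\delta\sqrt{D/N}+\delta/\sqrt n\Big)+o_p(n^{-1/2}).$$
*If $\delta^2\le n^{-1/(4\alpha+1)}\ell^{-4}$, the remainder is $O_p(t^2)+o_p(n^{-1/2})$.*

**Theorem 4.2 (Lower bound).** *Let $\alpha>0$, $D\le n$ and $st^2\le1$. Let $\vartheta$ be $\chi$ or $\tau$ on $\mathcal M_{\rm cov}(s,\alpha)$, or $\mu$ on $\mathcal M_{\rm ate}(s,\alpha;s',\alpha')$ with $s'\ge s$ and $\alpha'\le\alpha$. For all large $n$,*
$$\inf_{\hat\vartheta}\sup_PP\big\{|\hat\vartheta-\vartheta|\ge c(n^{-1/2}+t^2)\big\}\ge c.$$

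We call a rate *minimax* if such a lower bound holds and some estimator attains the rate in the $O_p$ sense.

**Corollary 4.3 (Minimax rates and the sharp threshold).**

*(a) If $\alpha>1/4$, $D=o(N)$ and $st^2\le1$, the minimax rate for $\chi$ and $\tau$ on $\mathcal M_{\rm cov}(s,\alpha)$ is $n^{-1/2}+t^2$. It is attained in polynomial time.*

*(b) Let $\alpha>1/2$, $0<\alpha'\le\alpha$ and $st^2\le1$. Suppose that, for some fixed $c>0$,*
$$s\le s'\le n^{2\alpha'/(2\alpha'+1)-1/(4\alpha+1)-c}.$$
*Then the minimax rate for $\mu$ on $\mathcal M_{\rm ate}(s,\alpha;s',\alpha')$ is $n^{-1/2}+t^2$.*

*(c) Let $1\le s\le p$ be any sequence. Consider $\chi$ or $\tau$ on $\mathcal M_{\rm cov}(s,\alpha)$ with $\alpha>1/4$, or $\mu$ on $\mathcal M_{\rm ate}(s,\alpha;s,\alpha)$ with $\alpha>1/2$. A uniformly root-$n$ consistent estimator exists if and only if $s=O(s_*)$. If $s=o(s_*)$, our estimators are asymptotically linear with the nonparametric efficient influence function.*

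*(d) If $\alpha\le1/4$, none of the three targets is uniformly root-$n$ estimable on these models, even for $s=1$.*

**Remark 1 (Confidence intervals).** The influence functions are bounded. Asymptotic linearity therefore gives normality whenever their variances stay away from zero. To estimate a variance, use the cross-fitted scores formed from $\hat m$ and $\hat\omega$, clipped to bounded ranges. These scores are bounded and $L_2$-consistent.

**Remark 2 (No PS model).** Take $\hat\omega\equiv1$ in Theorem 4.1. By (1), $t\sqrt{D/N}\asymp sk^{1/2-\alpha}\ell^2/\sqrt n$. The ATE estimator is then root-$n$ consistent for every PS satisfying overlap, provided $s\le n^{(2\alpha-1)/(4\alpha+1)}\ell^{-3}$. This already exceeds the sparsity that DML allows when both models are correct.

### 4.2. Theoretical properties of the nuisance estimators

Let $\mathcal G$ be generated by folds 0, 1 and 2 and the pairs $(X,W)$ of fold 3. Write $\hat b=\bar b+\xi$, where $\bar b=E(\hat b\mid\mathcal G)$.

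**Theorem 4.4 (OR estimator).** *Let Assumption 1 hold, with $m\in\mathcal A(s,\alpha)$ and $D=o(N)$. Then $\|m-\phi^\top\bar b\|_P=O_p(t)$. With probability tending to one, $\mathrm{Cov}(\xi\mid\mathcal G)\preceq(C/n)I$.*

Both vectors are supported on a $\mathcal G$-measurable set of at most $D$ entries. Hence $\|\hat m-m\|_P=O_p(t+\sqrt{D/n})=o_p(1)$.

**Theorem 4.5 (Balance).** *Let Assumptions 1 and 2 hold, with $D=o(N)$, and put*
$$\eta=\|\hat\omega-\omega\|_P^2/N+\sqrt{\ell/k}\,/n.$$
*With probability tending to one, the following hold for every block $B$, for the intercept viewed as a block of size one, and for every vector $v$:*
$$\|(z-\hat\Sigma Gz)_B\|^2\le C|B|\eta,\qquad P_7\{W(\phi^\top Gv)^2\}\le C\|\Pi_0v\|^2.$$

## 5. Comparative analysis

**Black-box methods.** Gu, Yin, Cai and Fan (2026) and Gu (2026) improve on DML by treating approximation and stochastic errors separately. Hu and Simchi-Levi (2026) prove the resulting two-learner bound sharp in the worst case over learner classes. That bound is at least of the order of the smaller squared regression error. For a common sparse additive class it therefore remains $sn^{-2\alpha/(2\alpha+1)}$, which is polynomially larger than $t^2$.

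**Ordered and unordered dictionaries.** For approximation indices $\xi_1,\xi_2$, Bradic, Chernozhukov, Newey and Zhu (2019) identify two root-$n$ boundaries. The boundary is $\xi_1+\xi_2=1/2$ for ordered dictionaries and $\max(\xi_1,\xi_2)=1/2$ for unordered ones. An additive dictionary is ordered within each covariate and unordered across covariates. For bounded $s$, Corollary 4.3 recovers the ordered boundary $\alpha=1/4$ for $\chi$ and $\tau$. As $\alpha$ grows, the exponent of $s_*$ approaches the sparse linear value $1/2$.

**Signal detection.** Ingster and Lepski (2003), Gayraud and Ingster (2012) and Kotekal and Gao (2023) obtain the detection radius $t$ in Gaussian white noise. Our lower bound adapts their prior to a confounding problem, in the manner of Robins et al. (2009) and Cai and Guo (2017). Those detection results do not provide functional estimators under an unknown dependent design.

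## 6. Discussion

Under sparse additive confounding, the irreducible bias comes from confounders that cannot be detected. Confounders that are detectable but poorly estimable can be adjusted for.

Some cases remain open. For the ATE with $1/4<\alpha\le1/2$, we prove only the lower bound. We do not determine the rate when $st^2\gg1$, or when one nuisance is sparser and the other smoother. We also do not claim that Remark 2 is sharp. Our procedures use $s$, $\alpha$ and the model constants. The pilot in the proof of Corollary 4.3(b) is an exhaustive search, although any learner of comparable accuracy can replace it.

# Supplement

## A. Preliminary lemmas

Besides the inequalities of Hoeffding and Bernstein, we use three published results.

**(F1)** (Brugiapaglia et al., 2021, Theorem 1.1.) Let $V,V_1,\dots,V_n\in\mathbb R^d$ be i.i.d. with entries bounded by $b$. Let $\mathcal T\subset\{v:\|v\|_1\le\sqrt u\}$, and let $\epsilon>0$ be below an absolute constant. Suppose $n\ge Cb^2\epsilon^{-2}u\log(ed)\log^2(ub^2/\epsilon)$. Then, with probability at least $1-2e^{-\epsilon^2n/(ub^2)}$,
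$$\sup_{v\in\mathcal T}\Big|n^{-1}\sum_i(v^\top V_i)^2-E(v^\top V)^2\Big|\le C\epsilon\Big\{1+\sup_{v\in\mathcal T}E(v^\top V)^2\Big\}.$$

**(F2)** (Hanson–Wright; Rudelson and Vershynin, 2013.) Let $\varepsilon,\varepsilon'$ be independent vectors with independent centered entries bounded by $b$. With probability at least $1-2e^{-x}$,
$$|\varepsilon^\top A\varepsilon'|\le Cb^2(\|A\|_F\sqrt x+\|A\|x).$$

**(F3)** (Bousquet, 2002.) Let $\bar V$ be the average of $n$ i.i.d. centered vectors with norm at most $b$ and covariance at most $vI$. With probability at least $1-e^{-x}$,
$$\|\bar V\|\le2E\|\bar V\|+C(\sqrt{vx/n}+bx/n).$$

Given fold 0, put $\Sigma=E(W\phi\phi^\top)$ and $\Sigma_a=P_a(W\phi\phi^\top)$. Call a vector *sparse* if it has at most $4N$ nonzero entries.

**Lemma S.1.** *With probability tending to one, for all sparse $v$ and all folds $a\ge1$,*
$$\kappa^{-1}\|v\|^2\le v^\top\Sigma v\le\|\phi^\top v\|_P^2\le\kappa\|v\|^2,\qquad|v^\top(\Sigma_a-\Sigma)v|\le C\ell^{-1/4}\|v\|^2.$$

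*Proof.* If $\int f=0$, then $\mathrm{Var}f(X_j)=\min_cE\{f(X_j)-c\}^2$ lies between $\kappa_0^{-1}\int f^2$ and $\kappa_0\int f^2$. Write $v=(v_0,v_+)$, with $v_0$ the intercept. By Assumption 1(b), $\mathrm{Var}(\phi^\top v)$ lies between $\kappa_0^{-2}\|v_+\|^2$ and $\kappa_0^2\|v_+\|^2$.

By Hoeffding's inequality, with probability tending to one, every centered feature has mean $O(\sqrt{\ell/n})$. Thus $|E\phi^\top v-v_0|\lesssim\sqrt{N\ell/n}\,\|v\|=o(\|v\|)$. Since $c_0\le E(W\mid X)\le1$, the first claim follows.

For the second, apply (F1) to $V=W\phi$ and the sparse unit vectors, with $u=4N$, $d\le p^2$ and $\epsilon=\ell^{-1/4}$. The required sample size is $O(N\ell^{7/2})=o(n)$. ∎

We work on these events in Sections B and C. They depend only on fold 0 and on the pairs $(X,W)$ of the fold concerned.

**Lemma S.2.** *Let $m\in\mathcal A(s,\alpha)$ have support $S_0$, and let $K=r2^l$ satisfy $k\le K\le N/s$. Then $m=\phi^\top\beta_K+e_K$, where $\beta_K$ uses only the intercept and the first $K-1$ features of each $j\in S_0$. Moreover, $\|e_K\|_P^2\lesssim sK^{-2\alpha}$, and $\|(\beta_K)_B\|\lesssim|B|^{-\alpha}$ for every high block $B$.*

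*Proof.* By Taylor's theorem, $f_j$ is within $C2^{-l'\alpha}$ of $V_{l'}$ in $L_2[0,1]$, for every $l'$. This bounds its block coefficients. Let $e_K$ be the sum of the projection residuals at level $l$, each centered under $P$, and absorb all constants into the intercept. Assumption 1(b) then bounds $\|e_K\|_P$. ∎

## B. Proofs of the properties of the nuisance estimators

### B.1. Preliminary analysis of the selection scores

Let $\beta^\circ=\beta_k$ and $\|v\|_\Sigma^2=v^\top\Sigma v$. Let $\beta^S$ be the $\Sigma$-projection of $\beta^\circ$ on the intercept and the low blocks of $S$. Define
$$d_S=\beta^\circ-\beta^S,\qquad\mathcal E(S)=\|d_S\|_\Sigma,\qquad g(S)=\beta^S+\Sigma d_S.$$
The vector $\Sigma d_S$ vanishes on the intercept and on the low blocks of $S$. A subscript $J$ denotes restriction to the low blocks of $J$, and $Q_J=\sum_{j\in J}Q_j$.

**Lemma S.3.** *There are $\epsilon_n\to0$ and a random $\bar t=O_p(t)$ such that the following holds with probability tending to one. If $|S|\le(J_*+1)s$, $|J_1|,|J_2|\le s$ and $Q_{J_1}(S)\le Q_{J_2}(S)$, then*
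$$\|g_{J_1}(S)\|\le2\|g_{J_2}(S)\|+\zeta(S),\qquad\zeta(S):=\epsilon_n\mathcal E(S)+\bar t.$$

*Proof.* On fold $a\in\{1,2\}$, let $\Phi_a$ have rows $\sqrt{8/n}\,W_i\phi(X_i)^\top$. The response vector, scaled in the same way, equals $\Phi_a\beta^\circ+e_a+\varepsilon_a$. By Lemma S.2 and Markov's inequality, $\|e_a\|=O_p(t)$. Given all $(X,W)$, the entries of $\varepsilon_a$ are independent, centered and $O(n^{-1/2})$.

Fix $S$ and $J$ with $|J|\le s$. The vector $g_J^{(a)}(S)$ is a linear map $A_a$ of this response. The map has rank at most $D$, and $\|A_a\|\le C$ by Lemma S.1. It sends $\Phi_a\beta^S$ to $\beta^S_J$.

Since $\Sigma d_S$ vanishes on the fitted entries, the least squares coefficient of $\Phi_ad_S$ has norm $O(\ell^{-1/4}\|d_S\|)$. Hence $A_a\Phi_ad_S=(\Sigma d_S)_J+O(\ell^{-1/4}\|d_S\|)$, and
$$g_J^{(a)}(S)=v_a+A_a\varepsilon_a,\qquad\|v_a-g_J(S)\|\lesssim\ell^{-1/4}\mathcal E(S)+\|e_a\|,$$
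where $v_a$ does not depend on the noise.

There are at most $e^{Cs\ell}$ pairs $(S,J)$. Apply Hoeffding's inequality and (F2) with $x=C's\ell$. By (1), simultaneously for all pairs,
$$|v_a^\top A_{3-a}\varepsilon_{3-a}|\lesssim\|v_a\|\sqrt{s\ell/n}\lesssim\|v_a\|t,\qquad|\varepsilon_1^\top A_1^\top A_2\varepsilon_2|\lesssim\frac{\sqrt{Ds\ell}+s\ell}n\lesssim t^2.$$
Put $u=\ell^{-1/4}\mathcal E(S)+t+\|e_1\|+\|e_2\|$. Then $|Q_J-\|g_J\|^2|\lesssim\|g_J\|u+u^2$, so
$$\|g_J\|^2/2-Cu^2\le Q_J\le2\|g_J\|^2+Cu^2.$$
Apply the lower bound to $J_1$ and the upper bound to $J_2$. ∎

### B.2. Proof of Theorem 4.4

Take $n$ so large that $\epsilon_n\le1/(4\sqrt\kappa)$. We omit the argument $S$ where it is clear.

*Forward step.* Let $J$ be the added set. Choose $J_0\supset S_0\setminus S$ of size $s$, disjoint from $S$. By orthogonality,
$$\mathcal E^2=(d_S)_{J_0}^\top g_{J_0}\le\sqrt\kappa\,\mathcal E\,\|g_{J_0}\|.$$
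The choice of $J$ gives $Q_{J_0\setminus J}\le Q_{J\setminus J_0}$. Lemma S.3 then yields
$$\mathcal E/\sqrt\kappa\le\|g_J\|+\|g_{J_0\setminus J}\|\le3\|g_J\|+\zeta.$$
If $\mathcal E\ge4\sqrt\kappa\,\bar t$, it follows that $\|g_J\|\ge\mathcal E/(6\sqrt\kappa)$. Comparing with the candidate $\beta^S+g_J/\kappa$ gives
$$\mathcal E(S\cup J)^2\le\mathcal E^2-\|g_J\|^2/\kappa\le\{1-1/(36\kappa^2)\}\mathcal E^2.$$
Adding indices never increases $\mathcal E$. After $J_*$ forward steps, the error is therefore at most $\max\{\mathcal E/(8\kappa),\,4\sqrt\kappa\,\bar t\}$.

*Pruning step.* Let $J\subset S$ be the retained set. Choose $J_0\subset S$ of size $s$ containing $S\cap S_0$. On $S$ we have $g=\beta^S$, and $\beta^\circ$ vanishes on $J\setminus J_0$. Hence $\|g_{J\setminus J_0}\|\le\|d_S\|$. By Lemma S.3,
$$\|\beta^\circ_{S_0\setminus J}\|\le\|d_S\|+\|g_{J_0\setminus J}\|\le3\|d_S\|+\zeta.$$
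Thus $\mathcal E(J)\le\sqrt\kappa\,\|\beta^\circ_{S_0\setminus J}\|\le4\kappa\,\mathcal E(S)+\sqrt\kappa\,\bar t$.

*Conclusion.* Each cycle replaces $\mathcal E$ by at most $\mathcal E/2+C\bar t$. Initially, $\mathcal E\le\|m\|_P+\|e_k\|_P\le2$. Therefore $\mathcal E(\hat S)\le2/n+C\bar t=O_p(t)$.

On fold 3, $\bar b-\beta^{\hat S}$ is the least squares coefficient of $\Phi_3d_{\hat S}+e_3$, so its norm is $O_p(t)$. It follows that $\|m-\phi^\top\bar b\|_P=O_p(t)$. Finally, $\xi$ is a linear map of $\varepsilon_3$ with bounded operator norm, which gives the covariance bound. ∎

### B.3. Proof of Theorem 4.5

By Lemma S.1, $\|\Pi M\Pi'\|\le q^4$ for large $n$ and all coordinate projections $\Pi,\Pi'$ of rank at most $2N$. For such $\Pi$,
$$\|\Pi L_i\|\le q^{4i},\qquad L_i=L_i\Pi_0\quad(i\ge1).\tag{2}$$
Applying Lemma S.1 to each vector $\Pi_iL_iv$ and summing over $i$ proves the second claim.

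Put $\hat\delta=\|\hat\omega-\omega\|_P$. Since $v^\top z=E\{W(\omega-\hat\omega)\phi^\top v\}$, we have
$$\|\Pi z\|\le\sqrt\kappa\,\hat\delta.\tag{3}$$
The vectors $z_i=L_iz$ therefore satisfy $\|\Pi z_i\|\lesssim q^{4i}\hat\delta$.

*Accuracy of the scores.* Condition on folds 0, 4 and 7 and on the earlier rounds, so that $L_i$ is fixed. Let $\nu_a=\{L_i(\hat z^{(i,a)}-z)\}_B$ for $a=1,2$. By (2), $\nu_a$ averages $n_i\asymp q^{2i}n$ centered vectors with norm $O(q^{4i}\sqrt N)$ and covariance at most $Cq^{8i}I$.

Put $\sigma_i=q^{2i}/\sqrt n$, and note that $N\ell\le n$ and $\ell\lesssim k\lesssim|B|$. Bernstein's inequality and (F3) give, for any fixed vector $v$,
$$|v^\top\nu_a|\lesssim\sigma_i\sqrt\ell\,\|v\|,\qquad\|\nu_a\|\lesssim\sigma_i\sqrt{|B|},$$
each with probability $1-O(p^{-4})$. Use the first bound with $v=(z_i)_B$. Use it again for $\nu_2$ with $v=\nu_1$, conditionally on $\nu_1$. A union bound over at most $p^3$ pairs $(i,B)$ yields
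$$\big|Q_{i,B}-\|(z_i)_B\|^2\big|\le\tfrac12\|(z_i)_B\|^2+C\sigma_i^2|B|\sqrt{\ell/k}.\tag{4}$$

*Unselected blocks.* If $B$ is not selected in round $i$, then $Q_{i,B}/|B|$ is at most the size-weighted average of this ratio over the selected blocks. By (4), that average is at most $\frac32\|\Pi_iz_i\|^2/N+C\sigma_i^2\sqrt{\ell/k}$. A second use of (4) gives
$$\|(z_i)_B\|^2\lesssim q^{4i}|B|\eta.\tag{5}$$

*Telescoping.* The recursion gives $z_i-z_{i+1}=(I-\Pi_i)z_i+\kappa^{-1}\hat\Sigma\Pi_iz_i$. Summing over $i$,
$$z-\hat\Sigma Gz=z_{i_*}+\sum_{i<i_*}(I-\Pi_i)z_i.$$
On each block, and on the intercept, the first term has norm $O(q^{4i_*}\hat\delta)=O(\hat\delta/\sqrt n)=O(\sqrt\eta)$. The sum vanishes on the intercept. On a block $B$, it has norm $O(\sqrt{|B|\eta})$ by (5). ∎

## C. Proofs of the upper bounds

It suffices to treat one cyclic shift. Put $\Delta=m-\hat m$, so that $\|\Delta\|_P=o_p(1)$.

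*Proof of Theorem 2.1.* With $\Delta'=\omega-\hat\omega$, the error equals
$$P_7\psi-P_7\{(U-\omega)\Delta\}-P_7\{(Y-m)\Delta'\}-P_7(\Delta\Delta').$$
Given the other folds, the two middle terms are centered and have variances $o_p(1/n)$.

By Theorem 4.4, $\Delta=f-\phi^\top\xi$ and $\Delta'=f'-\phi^\top\xi'$, where $P_7f^2=O_p(t^2)$ and $P_7f'^2=O_p(t'^2)$. Thus $P_7(ff')=O_p(tt')$.

Condition on everything except the responses in folds 3 and 6. Then $\xi$ and $\xi'$ are independent and centered, with covariances $O(1/n)$ and fixed sparse supports. By Lemma S.1:

- $P_7(f'\phi^\top\xi)$ has variance $O(P_7f'^2/n)$;
- $P_7(f\phi^\top\xi')$ has variance $O(P_7f^2/n)$;
- $\xi^\top\Sigma_7\xi'$ has variance $O(D/n^2)$.

All three terms are centered, so each is $o_p(n^{-1/2})$. ∎

*Proof of Theorem 4.1.* The error equals
$$P_7\psi+P_7\{W(\tilde\omega-\omega)(Y-m)\}-P_7\{(U-W\tilde\omega)\Delta\}.\tag{6}$$
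Write $P_6\{\phi(U-W\hat\omega)\}=z+\nu$. Given the other folds, $\Pi_0\nu$ is centered with covariance $O(1/n)$, so $\|\Pi_0\nu\|^2=O_p(N/n)=o_p(1)$.

Theorem 4.5 and (3) now give $P_7\{W(\tilde\omega-\omega)^2\}=O_p(\delta^2)+o_p(1)$. The weights depend on fold 7 only through $(X,W)$. Hence the second term of (6) is conditionally centered and equals $O_p(\delta/\sqrt n)+o_p(n^{-1/2})$.

Consider the third term. Since $G=G\Pi_0$, Theorem 4.5 shows that $P_7(W\Delta\phi^\top G\nu)$ is a linear form in $\Pi_0\nu$ with norm $O\{(P_7\Delta^2)^{1/2}\}$. This form is independent of fold 6, so its value is $o_p(n^{-1/2})$. Also, $P_7\{(U-W\hat\omega)\Delta\}$ differs from its conditional mean by $o_p(n^{-1/2})$.

Apply Lemma S.2 with the largest admissible $K$, so that $K\asymp N/s$. Then $\Delta=\phi^\top(\beta_K-\hat b)+e_K$, with
$$\|e_K\|_P\lesssim t(D/N)^\alpha\le t\sqrt{D/N}.$$
By the Cauchy–Schwarz inequality, (3) and Theorem 4.5, both $E\{(U-W\hat\omega)e_K\}$ and $P_7(We_K\phi^\top Gz)$ are $O_p(\delta\|e_K\|_P)$. With $y=z-\hat\Sigma Gz$, we obtain
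$$P_7\{(U-W\tilde\omega)\Delta\}=(\beta_K-\bar b)^\top y-\xi^\top y+O_p\big(t\delta\sqrt{D/N}\big)+o_p(n^{-1/2}).$$

By (1), $D\eta=O_p(t^2+\delta^2D/N)=o_p(1)$. The restriction of $y$ to the intercept and the low blocks of $\hat S\cup S_0$ has norm $O(\sqrt{D\eta})$. Since $y$ does not involve fold 3, $\xi^\top y=o_p(n^{-1/2})$.

Theorem 4.4 and Lemma S.1 give $\|\beta_K-\bar b\|=O_p(t)$. The intercept and low blocks therefore contribute $O_p(t\sqrt{D\eta})$ to $(\beta_K-\bar b)^\top y$. On the high blocks, $\bar b$ vanishes. Because $\alpha>1/2$, these blocks contribute at most
$$Cs\sum_{l\ge0}(2^lk)^{-\alpha}\sqrt{2^lk\eta}\lesssim sk^{1/2-\alpha}\sqrt\eta\asymp t\sqrt{D\eta}.$$
This proves the expansion.

Finally, $t^2N/D\asymp k^{-1/2}\ell^{-7/2}\gtrsim n^{-1/(4\alpha+1)}\ell^{-4}$, which gives the last claim. ∎

## D. Proofs of the lower bound and the threshold

*Proof of Theorem 4.2.* Let $X$ be uniform and $Y$ binary. For the term $n^{-1/2}$, take $\pi=1/2$ and $P(Y=1\mid T,X)=1/2+bT$, and apply the two-point argument to $b=0$ and $b=c/\sqrt n$. It remains to obtain $t^2$. For the model $\mathcal M_{\rm cov}$, set $\Lambda(v)=1/2+v$ below.

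*Step 1: the prior.* Let $\gamma$ be smooth, supported in $(0,1)$ and antisymmetric about $1/2$, with $\int\gamma^2=1$. Draw a uniform set $S$ of $s$ covariates and independent signs $\sigma_{jb}$. Put
$$f(x)=\varepsilon\sum_{j\in S}\sum_{b=0}^{k-1}\sigma_{jb}\gamma(kx_j-b),\qquad\varepsilon=\lambda k^{-\alpha},$$
where $\lambda>0$ is a small constant. The components have Hölder norms $O(\lambda)$ of orders $\alpha$ and $\alpha'$. Also,
$$\|f\|_\infty\lesssim\lambda\sqrt{st^2}\le\lambda,\qquad Ef(X)^2\asymp\lambda^2t^2.$$
The law of $f(X)$ does not depend on $(S,\sigma)$.

Under $P_f$, let $T$ and $Y$ be conditionally independent given $X$, with means $\Lambda(f)$ and $1/2+f$. All three targets are then zero.

Under $P_0$, let $(T,Y)$ be independent of $X$, with the same joint law as under $P_f$. Its nuisance functions are constant. For small $\lambda$, all these laws belong to the model, and under $P_0$,
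$$\chi=\mathrm{Cov}\{\Lambda(f(X)),f(X)\}\gtrsim\lambda^2t^2,\qquad\mu=\tau=\chi/\mathrm{Var}(T)\ge4\chi.$$

*Step 2: products of likelihood ratios.* Write $P_f\{(T,Y)=u\mid X\}=F_u(f(X))$ for $u\in\{0,1\}^2$. Each $F_u$ is $C^3$ and bounded below near zero. For two independent draws $f,f'$,
$$E_0\Big(\frac{dP_f}{dP_0}\frac{dP_{f'}}{dP_0}\Big)=1+\sum_u\frac{\mathrm{Cov}\{F_u(f(X)),F_u(f'(X))\}}{EF_u(f(X))}.\tag{7}$$

Let $H=|S\cap S'|$. Let $V$ and $V'$ be the parts of $f(X)$ and $f'(X)$ coming from $S\cap S'$. Integrating out the other covariates turns each covariance into $\mathrm{Cov}\{\bar F_u(V),\bar F_u(V')\}$. The function $\bar F_u$ has bounded derivatives up to order three and depends on the draws only through $H$.

Reflecting each coordinate within its cell sends $(V,V')$ to $(-V,-V')$. The odd and even parts of $\bar F_u$ therefore have zero cross-covariances. The odd part is $\bar F_u'(0)v+O(|v|^3)$, and the even part is $\bar F_u(0)+O(v^2)$.

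Since $EV^4=EV'^4\lesssim H^2\varepsilon^4$, the nonnegative quantity (7) is at most
$$1+A_H\frac{\varepsilon^2}k\sum_{j\in S\cap S'}\sum_b\sigma_{jb}\sigma'_{jb}+CH^2\varepsilon^4,$$
where $0\le A_H\le C$ does not depend on the signs.

*Step 3: the mixture.* Raise this bound to the power $n$, use $1+x\le e^x$, and average over the signs. The result is at most
$$\exp(CHn^2\varepsilon^4/k+CnH^2\varepsilon^4)\le\exp(C\lambda^4H\ell),$$
because $Hk\le D\le n$ and $n^2k^{-4\alpha-1}\le\ell$.

By Hoeffding's comparison, the moment generating function of the hypergeometric variable $H$ is bounded by that of $\mathrm{Bin}(s,s/p)$. The likelihood ratio of the mixture therefore has second moment at most $\exp(s^2p^{C\lambda^4-1})$.

The condition $st^2\le1$ gives $s^2\le n^{4\alpha/(4\alpha+1)}\le p^{4\alpha/(4\alpha+1)}$. For small $\lambda$, the second moment thus tends to one. Hence the total variation distance between the mixture and $P_0^{\otimes n}$ tends to zero, while the targets differ by at least $ct^2$. ∎

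*Proof of Corollary 4.3.* (a) Apply Theorem 2.1 to the numerator and the denominator of $\tau$. The denominator is at least $c_0(1-c_0)$. Theorem 4.2 gives the matching lower bound.

(b) The condition $st^2\le1$ gives $D\lesssim k^{\alpha+1}$, which is $o(N)$ because $\alpha>1/2$. It remains to supply a pilot.

Take $k'=r2^l\asymp(n/\ell)^{1/(2\alpha'+1)}$. Consider the additive functions that use $s'$ covariates and their first $k'$ uncentered basis functions, with all coefficients in $n^{-2}\mathbb Z\cap[-n^2,n^2]$. Compose them with $\Lambda$ and clip to $[c_0,1-c_0]$.

This finite class has log-cardinality $O(s'k'\ell)$. By the argument of Lemma S.2, it approximates $\pi$ with squared error $O(s'k'^{-2\alpha'})$. Bernstein's inequality and a union bound show that least squares over the class satisfies
$$\|\hat\pi-\pi\|_P^2=O_p\big(s'k'^{-2\alpha'}+s'k'\ell/n\big)=O_p\big\{s'(\ell/n)^{2\alpha'/(2\alpha'+1)}\big\}.$$
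The pilots $1/\hat\pi$ and $1/(1-\hat\pi)$ therefore meet the last condition of Theorem 4.1. That theorem and Theorem 4.2 give the claim.

(c) Suppose $s=O(s_*)$. Then $st^2\to0$, and $D\le n^{(4\alpha+3)/(8\alpha+2)+o(1)}=o(N)$ because $\alpha>1/4$. For $\alpha>1/2$, we also have
$$\frac{4\alpha-1}{8\alpha+2}+\frac1{4\alpha+1}=\frac12<\frac{2\alpha}{2\alpha+1}.$$
Thus (a) and (b) apply, and $t^2=O(n^{-1/2})$. If $s=o(s_*)$, the remainders in Theorems 2.1 and 4.1 are $o_p(n^{-1/2})$, and the delta method covers $\tau$.

Conversely, suppose $s/s_*\to\infty$ along a subsequence. Restrict to a smaller sparsity whose ratio to $s_*$ diverges so slowly that the conditions of Theorem 4.2 hold. That theorem excludes root-$n$ consistency.

(d) Apply the construction of Theorem 4.2 with $s=1$ and smoothness $1/4$. Here $D\asymp n/\sqrt\ell$ and $t^2=\ell^{1/4}n^{-1/2}\gg n^{-1/2}$. The laws constructed there also belong to every model of lower smoothness. ∎
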